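# An asymptotic expansion for the number of closed geodesics of a given type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count the closed geodesics of length at most $L$ in a mapping class group orbit on a closed negatively curved surface of genus $g$. We prove that the count is a finite sum of powers of $L$, up to an error $O(L^{6g-6-1/2+\varepsilon})$. The exponents are determined by the eigenvalues below $3/16$ of the foliated Laplacian on the moduli space of quadratic differentials. The result holds for every topological type. For simple and for filling curves it sharpens the power savings of Eskin–Mirzakhani–Mohammadi and Arana-Herrera. For the remaining types it gives the first error term.

## 1. Introduction

Let $S$ be a closed oriented surface of genus $g\ge2$, let $\mathrm{Mod}$ be its mapping class group, and put $h=6g-6$. A *multicurve* is a finite sum, with positive coefficients, of free homotopy classes of unoriented primitive essential closed curves. It need not be simple.

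Fix a filling geodesic current $\sigma$ and put $\ell=i(\sigma,\cdot)$. The length function of any negatively curved Riemannian metric has this form [O]. For a multicurve $\gamma_0$, set
$$\mathcal O=\mathrm{Mod}\cdot\gamma_0,\qquad N(L)=\#\{\gamma\in\mathcal O:\ell(\gamma)\le L\}.$$

### Previous results

Mirzakhani [M1, M2] proved that $N(L)\sim c_0L^h$ with $c_0>0$ for hyperbolic metrics. Erlandsson and Souto [ES1, ES2] proved this for all $\gamma_0$ and $\sigma$. The estimate
$$N(L)=c_0L^h+O(L^{h-\kappa})\tag{1.1}$$
is known in two cases:

* for simple rational $\gamma_0$ and negatively curved metrics, by Eskin, Mirzakhani and Mohammadi [EMM, Theorem 1.1];
* for filling $\gamma_0$ and any filling $\sigma$, by Arana-Herrera [AH].

In both cases $\kappa=\kappa(g)>0$ is unspecified. It comes from the mixing rate of the Teichmüller flow, after losses that depend on the dimension and on hyperbolicity constants.

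To my knowledge, no error term is known when $\gamma_0$ is neither simple nor filling. This is the remaining case of Wright's Problem 18.2 [W]; see [AH, §1]. Explicit error terms are known on the once-punctured torus, where simple curves are primitive lattice vectors [MR, Ri].

### New results

Let $\Delta$ be the foliated hyperbolic Laplacian on the principal stratum of unit area quadratic differentials of genus $g$. It acts on the $\mathrm{SO}(2)$-invariant $L^2$ functions for the Masur–Veech measure.

Avila and Gouëzel [AG, Main Theorem] proved that, for each $\delta>0$, the spectrum of $\Delta$ in $[0,1/4-\delta]$ consists of finitely many eigenvalues. List the distinct eigenvalues in $[0,1/4)$ as $0=\nu_0<\nu_1<\cdots$, and put
$$\kappa_j=1-\sqrt{1-4\nu_j}.$$
Let $m=m(g)\ge0$ be the last index with $\nu_m<3/16$, or equivalently with $\kappa_m<1/2$.

**Theorem 1.** *Let $\gamma_0$ be any multicurve with rational coefficients and $\sigma$ any filling current. There are real numbers $c_0>0,c_1,\dots,c_m$ such that, for every $\varepsilon>0$ and $L\ge1$,*
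$$N(L)=c_0L^{h}+\sum_{j=1}^m c_jL^{h-\kappa_j}+O_{\gamma_0,\sigma,\varepsilon}\big(L^{h-\frac12+\varepsilon}\big).$$
*For simple integral $\gamma_0$, the implied constant can be taken independent of $\gamma_0$.*

The saving $1/2$ does not depend on the genus, the metric or the curve.

**Corollary 2.** *For every such $\gamma_0$ and $\sigma$:*

1. *The estimate (1.1) holds with $\kappa=\kappa_1$ if $m\ge1$, and with every $\kappa<1/2$ if $m=0$.*
2. *If $T\ge L^{1/2+\varepsilon}$ and $T=o(L)$, then $N(L+T)-N(L)\sim hc_0TL^{h-1}$.*
3. *The series $\sum_{\gamma\in\mathcal O}\ell(\gamma)^{-z}$ continues meromorphically to $\operatorname{Re}z>h-1/2$. Its poles there are simple and lie among the points $h-\kappa_j$.*

Parts 1 and 2 are immediate from Theorem 1, and part 3 follows by partial summation. Part 1 contains [EMM, Theorem 1.1] and [AH, Theorem 1.1], and it settles Wright's problem on closed surfaces.

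Theorem 1 and Corollary 2 are unconditional. I do not prove that $m=0$, nor do I give a numerical lower bound for $\kappa_1$. Whether small eigenvalues exist is a question raised in [AG]. If some secondary coefficient is nonzero, Theorem 1 gives the exact order of the error in (1.1).

### Method

As in [EMM], the count is an integral over translated horospheres, and we use Margulis's thickening technique. Thickening a horosphere directly costs a power of the thickening scale that grows with $g$.

We avoid this cost by thickening halfway along the flow. At that time the horospheres lie over a lattice of mesh $L^{-1/2}$, so thickening at that scale gives a *bounded* function. This is a quantitative use of Mirzakhani's observation that an orbit of simple curves is dominated by the lattice of integral laminations. The second half of the flow is handled by a matrix coefficient estimate that applies to sharp cutoffs (§3). Together these give an expansion for weighted lattice counts (§4).

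In §§5–6 we turn an arbitrary orbit into such a weighted count. The idea of resolving crossings to obtain a simple multicurve is due to Erlandsson and Souto [ES1].

## 2. Period coordinates

We identify measured laminations with measured foliations and write $\mathcal{ML}$ for this space. A marked nonzero holomorphic quadratic differential $q$ has vertical and horizontal foliations $\mathfrak v(q)$ and $\mathfrak h(q)$, with $i(\mathfrak v(q),\mathfrak h(q))=\operatorname{area}(q)$. The map $(\mathfrak v,\mathfrak h)$ is a homeomorphism onto the set of jointly filling pairs [GM].

Let $\mathcal Q$ be the manifold of marked differentials with simple zeros and arbitrary area. For $q\in\mathcal Q$, let $\hat S$ be the orientation double cover, $\iota$ its involution, and $\Sigma\subset\hat S$ the set of zeros. Put
$$V=\{v\in H^1(\hat S,\Sigma;\mathbb R):\iota^*v=-v\},\qquad \Lambda=V\cap H^1(\hat S,\Sigma;\mathbb Z).$$
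Then $\dim V=h$, and $\Lambda$ is a lattice in $V$. We identify these spaces along paths by parallel transport, and normalize Lebesgue measure so that $\Lambda$ has covolume one.

The real and imaginary periods give local coordinates $q=(x,y)\in V\times V$. In them, $\operatorname{area}(q)=\omega(x,y)$ for a symplectic form $\omega$. The measure $\mu=dx\,dy$ is invariant under $\mathrm{Mod}$ and $\mathrm{SL}_2(\mathbb R)$. We write
$$a_t(x,y)=(e^tx,e^{-t}y),\quad u_t^+(x,y)=(x+ty,y),\quad u_t^-(x,y)=(x,y+tx).$$

Every point of $\mathcal Q$ lies in a *product chart* $X\times Y$, with $X\subset V$ an open cone and $Y\subset V$ an open ball. On such a chart, $\mathfrak v$ depends only on $x$ and $\mathfrak h$ only on $y$. These maps are train track coordinates, identifying $X$ and $Y$ with open subsets of $\mathcal{ML}$; see [EMM, §6].

Intersection with a fixed current is locally Lipschitz in such coordinates [AH, §4]. Thus $\ell(q):=\ell(\mathfrak v(q))$ is positive and locally Lipschitz on $\mathcal Q$, and $\ell(a_tq)=e^t\ell(q)$.

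Write $|e|$ for the length of a saddle connection $e$ of $\hat S$, and $\operatorname{sys}(q)$ for the least such length. The Avila–Gouëzel–Yoccoz norm of a tangent vector is
$$\|(v,v')\|_q=\sup_e\frac{|(v(e),v'(e))|}{|e|}.$$
Let $d$ be the associated path metric. We regard $v\in V$ as the tangent vector $(v,0)$, and write $q+v$ for the endpoint of the corresponding straight segment in period coordinates. We use three facts.

**(F1)** The metric $d$ is complete, and $\log\operatorname{sys}$ is $1$-Lipschitz [AGY, §2.2.2]. Along a path of length $D$, the norm of a parallel vector changes by a factor of at most $e^D$ [AG, Proposition 5.5]. These results are applied to the double covers. Completeness is stated in [AGY] for area one; it holds in general because the periods, and hence the area, stay bounded along a path of finite length.

Consequently, if $\|v\|_q\le1/2$, the segment from $q$ to $q+v$ exists. Its length is at most $-\log(1-\|v\|_q)\le2\|v\|_q$, and along it norms and $\operatorname{sys}$ change by a factor of at most $2$.

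**(F2)** The orbits of $a_t$ and $u^\pm_t$ have speed at most $1$. For $s\ge0$, the map $a_s$ is $e^{2s}$-Lipschitz, and $a_{-s}$ does not increase the norms of vectors in $V$. This is immediate from the definition.

**(F3)** For each $A$, the space $\{\operatorname{area}\le A\}/\mathrm{Mod}$ has finite measure, and $1/\operatorname{sys}$ is integrable on it. Indeed, the part where $\operatorname{sys}<\delta$ has measure $O(\delta^2)$ [MS, §10].

For $R\ge1$, define
$$r_R(q)=\frac1{R\operatorname{sys}(q)},\qquad B_R(q)=\{v\in V:\|v\|_q\le r_R(q)\}.$$

**Lemma 3.** *Every coset of $R^{-1}\Lambda$ has at most $C_gR^h\operatorname{vol}B_R(q)$ points in $4B_R(q)$, where $C_g$ depends only on $g$.*

*Proof.* We first show that every nonzero vector of the dual lattice has dual norm at least $\operatorname{sys}(q)/2$.

Such a vector is the restriction to $V$ of some $c\in H_1(\hat S,\Sigma;\mathbb Z)$. Suppose its dual norm is less than $D$. The dual unit ball is the closed convex hull of the functionals $e/|e|$. So $c$ agrees on $V$ with a finite sum $\sum t_ee$ satisfying $\sum|t_e||e|<D$. The real chain $z=\sum t_e(e-\iota e)$ has mass less than $2D$, and it represents the nonzero integral class $c-\iota c$.

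We now use the classical rounding argument in codimension one (cf. [Fe]). Let $z_0$ be an integral representative of this class. Choose a cell decomposition of $\hat S$ supporting $z$ and $z_0$, with coherently oriented faces. Write $z=z_0+\partial f$ for a real $2$-chain $f$, and set
$$z^\theta=z_0+\partial\lfloor f+\theta\rfloor\qquad(0\le\theta\le1).$$
On each edge, the coefficient of $z^\theta$ takes at most two consecutive integer values, and its mean is the coefficient of $z$. Hence the mean mass of $z^\theta$ equals the mass of $z$. Each $z^\theta$ is a homologically nontrivial integral relative cycle, so it contains an essential loop or an arc between distinct zeros. Therefore $\operatorname{sys}(q)<2D$, as claimed.

Mahler's transference theorem [Ca, Chapter VIII] bounds, in terms of the dimension, the product of the last successive minimum of a lattice and the first minimum of its dual. So $\Lambda$ contains $h$ independent vectors of norm $O_g(1/\operatorname{sys}(q))$. Thus $R^{-1}\Lambda$ has a fundamental domain inside $C_g'B_R(q)$. Its translates by the points being counted are disjoint, have volume $R^{-h}$, and lie in $(4+C_g')B_R(q)$. ∎

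## 3. Matrix coefficients with half a derivative

Fix $A>0$. Let $\pi(b)f=f\circ b^{-1}$ be the representation of $\mathrm{SL}_2(\mathbb R)$ on $\mathcal H=L^2(\{\operatorname{area}\le A\}/\mathrm{Mod})$. It is a multiple of the representation on the unit area locus. Let $H$ and $U_\pm$ be the generators of $\pi(a_t)$ and $\pi(u_t^\pm)$, and put $\|f\|_\pm=\|f\|+\|U_\pm f\|$.

**Proposition 4.** *Fix $0<\beta<1$. Suppose that $F,\Phi\in\mathcal H$ satisfy*
$$\|F\|_-\le1,\qquad\|\Phi\|\le1,\qquad\|\pi(u_t^+)\Phi-\Phi\|\le|t|^{1/2}\quad(|t|\le1).$$
*Then there are numbers $b_j=O(1)$ such that*
$$\langle\pi(a_s)\Phi,F\rangle=\sum_{\kappa_j<\beta}b_je^{-\kappa_js}+O(e^{-\beta s})\qquad(s\ge0).$$
*The implied constants depend only on $g$ and $\beta$.*

*Proof.* **Step 1.** We show that, for $f$ in the domain of $U_+$,
$$\langle\pi(a_s)f,F\rangle=\sum_{\kappa_j<\beta}b_j(f,F)e^{-\kappa_js}+O\big(\|f\|_+\|F\|_-e^{-\beta s}\big),\tag{3.1}$$
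with $|b_j(f,F)|\ll\|f\|_+\|F\|_-$. We use the differential equation given by the Casimir operator, in the manner of Ratner [Ra] and Burger [Bu].

First work in an irreducible unitary representation, with $\|f\|_+=\|F\|_-=1$. The Casimir operator $H^2+2H+4U_-U_+$ acts by a real scalar $-4\nu$. Put
$$\xi^2=1-4\nu,\qquad z(s)=e^s\langle\pi(a_s)f,F\rangle.$$
Since $U_+\pi(a_s)=e^{-2s}\pi(a_s)U_+$, we have
$$z''-\xi^2z=E(s):=4e^{-s}\langle\pi(a_s)U_+f,U_-F\rangle.$$
This holds first for smooth vectors. These form a core for each of $U_\pm$, so it holds in general in the sense of distributions, and hence classically. We also have $|z(s)|\le e^s$ and $|E(s)|\le4e^{-s}$. Let $\xi_0=(1-\beta)/2$.

Suppose $\xi^2\le\xi_0^2$, which includes imaginary $\xi$. Write
$$z(s)=z_0(s)+\int_0^s\frac{\sinh\xi(s-t)}{\xi}E(t)\,dt,$$
where $z_0$ solves the homogeneous equation. The integral is $O(se^{\xi_0s})$. So $z_0=O(1)$ on $[0,1]$, which gives $z_0(s)=O((1+s)e^{\xi_0s})$ uniformly in $\xi$. Hence $e^{-s}z(s)=O(e^{-\beta s})$.

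Suppose instead that $\xi>\xi_0$. Write
$$z(s)=be^{\xi s}+b'e^{-\xi s}-\frac1{2\xi}\int_0^\infty e^{-\xi|s-t|}E(t)\,dt.$$
The last term is $O(1)$. If $\xi>1$, the bound $|z|\le e^s$ forces $b=0$, and evaluation at $0$ gives $b'=O(1)$. If $\xi\le1$, evaluation at $0$ and $1$ gives $b,b'=O(1)$. In both cases
$$e^{-s}z(s)=be^{-(1-\xi)s}+O(e^{-s}).$$

Now decompose $\mathcal H$ as a direct integral of irreducible representations. Those with $0<\xi<1$ are complementary series. They are spherical, so almost every such $\nu$ lies in the spectrum of $\Delta$. By the theorem of Avila and Gouëzel, the values $\xi\in(\xi_0,1]$ that occur are finitely many of the numbers $1-\kappa_j$. Integrating and applying Cauchy–Schwarz proves (3.1).

**Step 2.** For $n\ge0$, put $\Psi_n=e^{2n}\int_0^{e^{-2n}}\pi(u_t^+)\Phi\,dt$. Then
$$\|\Psi_n-\Phi\|\le e^{-n},\qquad\|U_+\Psi_n\|\le e^n.$$
Set $\Psi_{-1}=0$ and $f_n=\pi(a_n)(\Psi_n-\Psi_{n-1})$. We obtain
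$$\|f_n\|_+\ll e^{-n},\qquad\pi(a_s)\Phi=\sum_{n\ge0}\pi(a_{s-n})f_n.$$
The terms with $n>s$ contribute $O(e^{-s})$. Apply (3.1) to the others. The errors sum to
$$O\Big(\sum_{n\le s}e^{-n}e^{-\beta(s-n)}\Big)=O(e^{-\beta s}).$$
Put $b_j=\sum_{n\ge0}e^{\kappa_jn}b_j(f_n,F)$. This series converges geometrically, and its terms with $n>s$ contribute $O(e^{-s})$ to $b_je^{-\kappa_js}$. ∎

## 4. Weighted lattice counts

Let $\mathcal Z_R\subset\mathcal Q$ be the locus where $x\in R^{-1}\Lambda$, and write $\mathcal Z=\mathcal Z_1$. Let $M_R$ be the measure on $\mathcal Z_R$ given locally by
$$M_R=R^{-h}\sum_{x\in R^{-1}\Lambda}\delta_x\otimes dy.$$

**Definition.** A *weight of range $k\ge0$* is a bounded measurable function $w:\mathcal Z\to\mathbb R$ that is

* invariant under $\mathrm{Mod}$;
* invariant under $(x,y)\mapsto(x,ty)$ for $t>0$;
* locally constant on $\{q\in\mathcal Z:\operatorname{sys}(q)>k\}$.

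Define $w_R(x,y)=w(Rx,Ry)$ on $\mathcal Z_R$.

**Theorem 5.** *Let $w$ be a weight of range $k$. Let $\phi=\phi_0\mathbf 1_{\{e^{-1}<\ell\le1\}}$, where $\phi_0$ is a compactly supported Lipschitz function on $\mathcal Q$. Then there are numbers $d_j=O(1)$ such that, for $t\ge0$,*
$$I(t):=\int\phi\,w_{e^t}\,dM_{e^t}=\sum_{j=0}^md_je^{-\kappa_jt}+O\big(e^{-(1/2-\varepsilon)t}\big).$$
*The implied constants depend on $w$ only through $k$ and $\sup|w|$.*

*Proof.* Let $R$ be large, let $0\le s\le\log R$, and put $L=Re^s$. The map $a_{-s}$ sends $M_R$ to $M_L$, and $w_L\circ a_{-s}=w_R$. Hence
$$I(\log L)=\int(\phi\circ a_{-s})\,w_R\,dM_R.\tag{4.1}$$

**Step 1: a bounded thickening.** Put $\delta=1/(100(k+1))$. Fix a Lipschitz function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. For $p\in\mathcal Q$ and $v\in V$, set
$$\Theta_R(p,v)=\chi\Big(\frac{r_R(p)}\delta\Big)\,\frac{\chi(\|v\|_p/r_R(p))}{c_\chi\operatorname{vol}B_R(p)}.$$
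The constant $c_\chi$ depends only on $\chi$ and $h$, and is chosen so that $\int_V\Theta_R(p,v)\,dv=\chi(r_R(p)/\delta)$. Define the $\mathrm{Mod}$-invariant function
$$F_R(q)=R^{-h}\sum_{v\in x(q)+R^{-1}\Lambda}w_R(q-v)\,\Theta_R(q-v,v).$$
Here we omit those $v$ for which the segment from $q$ to $q-v$ does not exist.

The change of variables $(p,v)\mapsto(p+v,v)$ on the space of segments gives
$$\int fF_R\,d\mu=\iint f(p+v)\,w_R(p)\,\Theta_R(p,v)\,dv\,dM_R(p).\tag{4.2}$$
If $\Theta_R(q-v,v)\ne0$, then (F1) gives $v\in4B_R(q)$ and $\Theta_R(q-v,v)\ll1/\operatorname{vol}B_R(q)$. By Lemma 3, $|F_R|\ll1$ everywhere. The same bound for $w=1$ gives
$$\iint f(p+v)\,\Theta_R(p,v)\,dv\,dM_R(p)\ll\int f\,d\mu\qquad(f\ge0).\tag{4.3}$$

We also claim that
$$|F_R(u_t^-q)-F_R(q)|\ll|t|\qquad(|t|\le\delta).\tag{4.4}$$
The flow $u_t^-$ fixes $x$, so the index set of the sum does not change. Suppose the term indexed by $v$ is nonzero for some $|t|\le\delta$. Then $r_R(q)\le2\delta$ and $v\in2B_R(q)$, by (F1) and (F2). So the path $p_t=u_t^-q-v$ exists for all $|t|\le\delta$. It lies in $\mathcal Z_R$, has speed at most $2$, and satisfies $r_R(p_t)\le4\delta$.

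In particular $R\operatorname{sys}(p_t)>k$, so $w_R(p_t)$ is constant. By (F1), the logarithms of $r_R(p_t)$, of $\operatorname{vol}B_R(p_t)$ and, if $v\neq0$, of $\|v\|_{p_t}$ are uniformly Lipschitz in $t$. Hence $\Theta_R(p_t,v)$ has Lipschitz constant $O(1/\operatorname{vol}B_R(q))$. Summing with Lemma 3 proves (4.4).

**Step 2: the oscillation of $\phi$.** Let $K_n$ be the closed $n$-neighbourhood of $\operatorname{supp}\phi_0$. It is compact by (F1). Choose $A$ larger than the area on $K_2$. The projection $K_2\to\mathcal Q/\mathrm{Mod}$ has bounded multiplicity, and $a_s$ preserves $\mu$ and area. So (F3) gives, uniformly in $s$,
$$\int_{K_2}r_R(a_sq)\,d\mu(q)\ll R^{-1}.\tag{4.5}$$

Let $C$ be a Lipschitz constant for $\log\ell$ on $K_2$. For a positive continuous function $f$, put
$$\Omega_f=\mathbf 1_{K_1}\cdot\Big(f+\mathbf 1_{\{\operatorname{dist}(\log\ell,\{-1,0\})\le Cf\}}\Big).$$
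Then
$$|\phi(q')-\phi(q)|\ll\Omega_f(q)\quad\text{if }d(q,q')\le\min(f(q),1).\tag{4.6}$$
If moreover $f(a_tq)\le3f(q)$ for $0\le t\le1$, then
$$\int\Omega_f\,d\mu=\int_{K_2}\int_0^1\Omega_f(a_tq)\,dt\,d\mu(q)\ll\int_{K_2}f\,d\mu.\tag{4.7}$$
Indeed, $\log\ell(a_tq)=t+\log\ell(q)$, so the second indicator is nonzero only on a set of $t$ of length $O(f(q))$.

**Step 3: the cost of thickening.** We show that
$$I(\log L)=\int(\phi\circ a_{-s})\,F_R\,d\mu+O(R^{-1}).\tag{4.8}$$
By (4.1) and (4.2), the difference between $I(\log L)$ and the integral is $O(E_1+E_2)$, where
$$E_1=\iint\big|\phi(a_{-s}(p+v))-\phi(a_{-s}p)\big|\,\Theta_R(p,v)\,dv\,dM_R(p),$$
$$E_2=M_L\{p\in K_0:r_R(a_sp)\ge\delta/2\}.$$

On the support of $\Theta_R$, (F1) and (F2) give
$$d(a_{-s}p,a_{-s}(p+v))\le2r_R(p)\le4r_R(p+v)\le1.$$
Take $f=4\,r_R\circ a_s$. Applying (4.6), (4.3), (4.7) and (4.5) in turn gives $E_1\ll\int\Omega_f\,d\mu\ll R^{-1}$.

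To bound $E_2$, we thicken at scale $L$. Since $L$ is large, $\int\Theta_L(p,v)\,dv=1$ for $p\in K_0$. On the support of this kernel, $d(p,p+v)\ll1/L$. Our assumption $s\le\log R$ says that $e^{2s}\le L$, so (F2) gives $d(a_sp,a_s(p+v))\ll1$. Thus $r_R(a_s(p+v))\gg1$ whenever $p$ belongs to the set defining $E_2$. By (4.3) at scale $L$, and then (4.5),
$$E_2\ll\int_{K_1}r_R\circ a_s\,d\mu\ll R^{-1}.$$
This proves (4.8).

**Step 4: the spectral expansion.** Let $\Phi\in\mathcal H$ be the sum of the translates of $\phi$ under $\mathrm{Mod}$, taken modulo the kernel of its action. The integral in (4.8) is $\langle\pi(a_s)\Phi,F_R\rangle$.

Step 1 gives $\|F_R\|_-\ll1$. Since $\phi$ is bounded, (4.6) and (4.7) with the constant function $f=|t|$ give $\|\phi\circ u_t^+-\phi\|_2^2\ll|t|$ for $|t|\le1$. The same bound holds for $\Phi$, by bounded multiplicity.

Choose $\beta<1$ with $\beta>2\kappa_m$ and $\beta>1-2\varepsilon$. Apply Proposition 4 with $R=e^n$ and $s=t-n$, where $n$ is a large integer. We obtain numbers $d_j(n)=O(e^{\kappa_jn})$ with
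$$I(t)=\sum_{\kappa_j<\beta}d_j(n)e^{-\kappa_jt}+O(e^{-\beta n})\qquad(2n-3\le t\le2n).\tag{4.9}$$

**Step 5: matching the coefficients.** The ranges in (4.9) for $n$ and $n+1$ both contain $[2n-1,2n]$. The finitely many functions $e^{-\kappa_jt}$ are linearly independent on a unit interval. Therefore
$$|d_j(n+1)-d_j(n)|\ll e^{(2\kappa_j-\beta)n}.$$
For $j\le m$ the exponent is negative, so $d_j(n)=d_j+O(e^{(2\kappa_j-\beta)n})$ for some $d_j=O(1)$. For $j>m$ it is positive, so $d_j(n)=O(e^{(2\kappa_j-\beta)n})$. Substitution in (4.9) gives the expansion, with error $O(e^{-\beta t/2})$. The $d_j$ do not depend on $\beta$, by uniqueness of asymptotic expansions. ∎

## 5. The weight of an orbit

After scaling, we may assume that $\gamma_0$ has integer coefficients. We view each $\gamma\in\mathcal O$ as a family of closed curves, with repetitions. Take its hyperbolic geodesic representative, draw repeated components in parallel, and perturb slightly to general position. The number $k$ of double points is the self-intersection number, so it is the same throughout $\mathcal O$.

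Let $q\in\mathcal Z$. The horizontal coordinate measured from a zero is well defined on $S$ up to sign and integers.

* Its level set $1/2$ is a disjoint union of closed vertical leaves, which we call *strands*.
* Its level set $0$, denoted $\Gamma$, consists of a trivalent graph with $6g-6$ edges and possibly some circles. The vertices are the zeros.

The complement of $\Gamma$ is a union of cylinders of width $1$ around the strands. Thus $\mathfrak v(q)$ is the simple multicurve formed by the strands.

A *rung* is an embedded horizontal segment of length $1$ that avoids the zeros and has both endpoints on strands. It is determined by its midpoint, which lies on $\Gamma$.

A *diagram* is a set of at most $k$ disjoint rungs. It determines a family of closed curves, obtained from the strands by inserting a crossing at each rung. That is, we take a thin rectangle about the rung, with vertical sides on strands, and replace those sides by the two diagonals.

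Let $\mathcal C(q)$ be the set of $\gamma\in\mathcal O$ that arise from diagrams, up to homotopy, and put
$$w(q)=\#\mathcal C(q).$$
The curves of a diagram are transverse to the horizontal foliation, so they realize their intersection number with it [FLP, Exposé 5]. Hence
$$i(\gamma,\mathfrak h(q))=\operatorname{area}(q)=\omega(x,y)\qquad(\gamma\in\mathcal C(q)).\tag{5.1}$$

**Lemma 6.** *The function $w$ is a weight of range $k$.*

*Proof.* The two invariance properties are clear.

*Boundedness.* Inserting a crossing changes the number of components by at most one. So if $\mathcal C(q)\ne\emptyset$, the number of strands is bounded in terms of $\gamma_0$. The same is then true of the number of circles in $\Gamma$. Cut each circle at a point and regard it as an edge.

Prescribe the number $n\le k$ of rungs and the edge containing each midpoint. There are boundedly many choices, and for each the midpoints range over a box in $\mathbb R^n$. Each rung endpoint moves along a strand at unit speed, and no edge is longer than an adjacent strand. So the positions where two endpoints coincide form a union of boundedly many affine hyperplanes, or the whole box. The complement has boundedly many components, and the homotopy class is constant on each.

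*Local constancy.* Suppose that $q\in\mathcal Z$ has no horizontal saddle connection of length at most $k$. We show that $\mathcal C$ is constant near $q$. This applies when $\operatorname{sys}(q)>k$. It also applies almost everywhere on $\mathcal Z$, which gives measurability.

If the claim fails, there are $q_n,q_n'\to q$ in $\mathcal Z$ and $\gamma_n\in\mathcal C(q_n)\setminus\mathcal C(q_n')$. Identify nearby surfaces by piecewise affine maps; these preserve the horizontal coordinate. Along a subsequence, the rungs of diagrams for $\gamma_n$ converge to at most $k$ horizontal paths of length $1$ in $q$.

A component $J$ of their union has total length at most $k$, so it contains no saddle connection. It contains no closed leaf either, since the boundary of the corresponding cylinder would contain a saddle connection of length at most $k$. Thus $J$ is a segment or a subtree of a tripod centred at a zero. A neighbourhood of $J$ is isometric to a neighbourhood of the same tree in the plane or in the cone of angle $3\pi$.

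For $q'\in\mathcal Z$ near $q$, slightly smaller model neighbourhoods embed isometrically and disjointly in $q'$. The embeddings can be chosen continuous in $q'$, preserving directions and the horizontal coordinate. For large $n$, they carry the diagram of $\gamma_n$ continuously along the straight path from $q_n$ to $q_n'$. Hence $\gamma_n\in\mathcal C(q_n')$, a contradiction. ∎

Call $\eta\in\mathcal{ML}$ *generic* if it is the horizontal foliation of some element of $\mathcal Q$ without horizontal saddle connections. Then every infinite half-leaf is dense, and no Whitehead move is possible. As a geodesic lamination, $\eta$ has only ideal triangles as complementary regions.

**Lemma 7.** *For every generic $\eta$ and every $\gamma\in\mathcal O$, there is $q\in\mathcal Z$ with*
$$\mathfrak h(q)=\eta,\qquad\gamma\in\mathcal C(q),\qquad i(\mathfrak v(q),\cdot)\le i(\gamma,\cdot)\ \text{ on }\mathcal{ML}.$$

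*Proof.* Realize $\eta$ and $\gamma$ geodesically. Perturb $\gamma$ as above, keeping it transverse to $\eta$ and placing its $k$ double points off $\eta$.

We use the standard passage from laminations to foliations [Le, PH]. Take a thin train track neighbourhood $W$ of $\eta$ that misses the double points and meets $\gamma$ in a union of ties. The components of $S\setminus W$ are trigons, and each arc of $\gamma$ in a trigon joins two different sides. Replace $\eta$ by the measured foliation of $W$ that is transverse to the ties and has the same branch weights.

Call two arcs in a trigon *linked* if their endpoints alternate on its boundary. Linked arcs intersect, so there are at most $k$ linked pairs.

Two linked arcs have endpoints on a common side. The arcs leaving that side define a permutation, whose inversions are the linked pairs among them. So some two arcs with consecutive endpoints on that side are linked. Exchange these two endpoints. This lowers the number of linked pairs by one, and every arc still joins different sides.

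Record a leaf segment of $W$ next to that side, joining the two ties. Inserting a crossing along this segment undoes the exchange up to homotopy. Repeat the operation, placing each new segment closer to the trigons than the previous ones.

After at most $k$ steps, the arcs can be drawn disjointly. Together with $\gamma\cap W$ they form a family $\lambda$ of disjoint simple curves. We recover $\gamma$ from $\lambda$ by inserting crossings along the recorded segments.

Each exchange can also be realized by cutting and rejoining the two linked paths at a point where they meet. Undoing the perturbation, we see that $\lambda$ is homotopic to a family of piecewise geodesic loops that runs over $\gamma$ exactly once, counted with multiplicity. Measuring these loops against a geodesic lamination without closed leaves, and then using density, gives $i(\lambda,\cdot)\le i(\gamma,\cdot)$.

Now collapse each trigon to a tripod, sending its arcs of $\lambda$ to distinct noncentral points. We obtain a measured foliation of $S$ that represents $\eta$ and is transverse to $\lambda$. Every infinite half-leaf meets $\lambda$.

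Cut along $\lambda$, and along each prong up to its first point on $\lambda$. The pieces are foliated rectangles and annuli. Realize them as Euclidean pieces of horizontal width $1$, with each prong of length $1/2$. This defines $q\in\mathcal Z$ with horizontal foliation $\eta$ and strands $\lambda$. The recorded segments are rungs, so $\gamma\in\mathcal C(q)$. ∎

**Lemma 8.** *Let $K\subset\mathcal Q$ be compact and let $\sigma'$ be a geodesic current. There are $C$ and $L_0$ with the following property. If $q=(x,y)\in\mathcal Z$ and $(x/L,y)\in K$ for some $L\ge L_0$, then*
$$|i(\sigma',\gamma)-i(\sigma',\mathfrak v(q))|\le C\qquad(\gamma\in\mathcal C(q)).$$

*Proof.* Use the flat metric of $(x/L,y)$, in which rungs have length $1/L$. Strands that meet no rung of the diagram are common to both multicurves, and we discard them. The endpoints of the rungs cut the other strands into at most $2k$ vertical arcs. Both multicurves traverse each of these arcs once, and $\gamma$ also traverses each rung twice.

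Each component is a limit of curves transverse to the horizontal foliation. So in the universal cover, the distance between two of its points is at least the vertical length between them. One period has total length at least $\min_K\operatorname{sys}$ and horizontal length at most $2k/L$. For large $L$, the lifts are therefore quasigeodesics with uniform constants. By compactness of $K$, they are also uniform quasigeodesics for a fixed hyperbolic metric.

For a hyperbolic geodesic $G$, let $s_G(p)\in\{-1,0,1\}$ record the side of $G$ on which $p$ lies. Put
$$d'(p,p')=\tfrac12\int|s_G(p)-s_G(p')|\,d\sigma'(G).$$
This is a $\pi_1(S)$-invariant pseudometric. It is additive along hyperbolic geodesics, and it is bounded on pairs at bounded hyperbolic distance. The $d'$-length of one period of a closed geodesic is its intersection number with $\sigma'$.

By the Morse lemma, the successive break points of a lifted component lie within bounded distance of its axis. They occur in order along the axis, up to bounded error. Hence both intersection numbers in the statement equal, up to $O(k)$, the sum of the $d'$-distances between the endpoints of the lifted vertical arcs. ∎

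**Lemma 9.** *Suppose that $\lambda,\eta\in\mathcal{ML}$ jointly fill. If $\lambda'\in\mathcal{ML}$ satisfies $i(\lambda',\cdot)\le i(\lambda,\cdot)$ on $\mathcal{ML}$ and $i(\lambda',\eta)=i(\lambda,\eta)$, then $\lambda'=\lambda$.*

*Proof.* We use Minsky's inequality and its equality case [GM, Theorem 5.1]. For nonzero differentials $q,q'$ on the same Riemann surface,
$$i(\mathfrak v(q'),\mathfrak h(q))^2\le\operatorname{area}(q)\operatorname{area}(q'),$$
with equality only if $q'$ is a positive multiple of $q$.

Let $q$ have foliations $(\lambda,\eta)$. After scaling $\eta$, we may assume it has area $1$. By the Hubbard–Masur theorem [HM], there is $q'$ on the same Riemann surface with $\mathfrak v(q')=\lambda'$. Let $A'$ be its area. Then
$$A'=i(\lambda',\mathfrak h(q'))\le i(\lambda,\mathfrak h(q'))\le\sqrt{A'},\qquad 1=i(\lambda',\eta)\le\sqrt{A'}.$$
So $A'=1$ and equality holds, which gives $q'=q$. ∎

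## 6. Proof of Theorem 1

**Charts and a partition of unity.** Let $P=\{\lambda\in\mathcal{ML}:\ell(\lambda)=1\}$. Generic foliations are dense, so for each $\lambda\in P$ there is a generic $\eta$ with $i(\lambda,\eta)>0$. This pair jointly fills, and the corresponding differential has simple zeros.

We can therefore cover $P$ by the cones $X_a$ of finitely many product charts $X_a\times Y_a$. Choose each chart so that its closure, apart from $x=0$, lies in a larger product chart.

Choose simple closed curves $\alpha_1,\dots,\alpha_D$ whose intersection numbers determine a measured lamination [FLP]. For a nonzero current $\gamma$, put
$$\mathbf i(\gamma)=\ell(\gamma)^{-1}\big(i(\alpha_1,\gamma),\dots,i(\alpha_D,\gamma)\big).$$
This map embeds $P$ in $\mathbb R^D$. Choose $\theta_a\in C_c^\infty(\mathbb R^D)$ such that $\sum_a\theta_a=1$ near $\mathbf i(P)$, and such that $\operatorname{supp}\theta_a$ is disjoint from $\mathbf i(P\setminus X_a)$. Put $\rho_a=\theta_a\circ\mathbf i$.

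**Claim.** *For every $\gamma\in\mathcal O$ with $\ell(\gamma)$ sufficiently large:*

1. *$\sum_a\rho_a(\gamma)=1$.*
2. *If $\rho_a(\gamma)\ne0$, then for every generic $y\in Y_a$ there is $x\in\Lambda\cap X_a$ with $\gamma\in\mathcal C(x,y)$.*

To prove this, recall that the currents with $\ell=1$ form a compact set, and that currents with zero self-intersection are measured laminations [Bo]. So if $\gamma_n\in\mathcal O$ and $\ell(\gamma_n)\to\infty$, a subsequence of $\gamma_n/\ell(\gamma_n)$ converges to some $\lambda\in P$. This proves part 1.

Suppose part 2 fails along such a sequence, for generic points $y_n\to y\in\overline{Y_a}$. Then $\mathbf i(\lambda)\in\operatorname{supp}\theta_a$. So $\lambda\in X_a$, and $\lambda$ and $y$ jointly fill.

Apply Lemma 7 to $y_n$ and $\gamma_n$ to obtain $q_n$. By the inequality in that lemma, a subsequence of $\mathfrak v(q_n)/\ell(\gamma_n)$ converges to some $\lambda'$ with $i(\lambda',\cdot)\le i(\lambda,\cdot)$. By (5.1), $i(\lambda',y)=i(\lambda,y)$. Lemma 9 gives $\lambda'=\lambda$. Hence $\mathfrak v(q_n)\in X_a$ for large $n$, so $q_n$ lies in the chart. This contradiction proves the claim.

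**Comparison with the weighted count.** Fix $a$. For $y\in Y_a$ outside countably many hyperplanes, $y$ is generic and $\omega(\cdot,y)$ is injective on $\Lambda$. For such $y$, consider the pairs
$$(x,\gamma),\qquad x\in\Lambda\cap X_a,\quad\gamma\in\mathcal C(x,y).$$
By (5.1), each $\gamma$ occurs in at most one pair. By the claim, every sufficiently long $\gamma$ with $\rho_a(\gamma)\ne0$ occurs. Each $x$ occurs in exactly $w(x,y)=O(1)$ pairs.

Apply Lemma 8 to $\sigma$ and to $\alpha_1,\dots,\alpha_D$, with $K=(\overline{X_a}\cap P)\times\overline{Y_a}$. Apart from boundedly many pairs, we get
$$\ell(\gamma)=\ell(x)+O(1),\qquad\rho_a(\gamma)=\rho_a(x)+O(1/\ell(x)),$$
uniformly in $y$.

There are $O(L^h)$ points of $\Lambda\cap X_a$ with $\ell(x)\le L$. There are $O(L^{h-1})$ with $\ell(x)=L+O(1)$. Indeed, $\ell$ is Lipschitz and homogeneous on a slightly larger cone, so the lattice cells of these points lie in a shell of volume $O(L^{h-1})$. Consequently
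$$\sum_{\substack{\gamma\in\mathcal O\\L/e<\ell(\gamma)\le L}}\rho_a(\gamma)=\sum_{\substack{x\in\Lambda\cap X_a\\L/e<\ell(x)\le L}}\rho_a(x)\,w(x,y)+O(L^{h-1}).\tag{6.1}$$

**Conclusion.** Choose $\psi_a\in C_c^\infty(Y_a)$ with integral $1$, and integrate (6.1) against $\psi_a(y)\,dy$. The sum on the right becomes $L^h\int\phi_aw_L\,dM_L$, where
$$\phi_a(x,y)=\rho_a(x)\,\psi_a(y)\,\mathbf 1_{\{e^{-1}<\ell(x)\le1\}}.$$
This function has the form required in Theorem 5: multiply $\rho_a\psi_a$ by a cutoff in $\ell$ that equals $1$ on $[e^{-1},1]$. By Lemma 6, $w$ is a weight. Summing over $a$ gives
$$N(L)-N(L/e)=\sum_{j=0}^md_jL^{h-\kappa_j}+O(L^{h-1/2+\varepsilon}).$$
Summing over the scales $L,L/e,L/e^2,\dots$ that are at least $1$ proves the expansion, with
$$c_j=\frac{d_j}{1-e^{-(h-\kappa_j)}}.$$
The coefficient $c_0$ equals $\lim N(L)/L^h$, which is positive by [ES2].

Finally, suppose that $\gamma_0$ is simple and integral. Then $k=0$ and $w(q)=\mathbf 1_{\mathcal O}(\mathfrak v(q))\le1$. The identity $\sum_a\rho_a=1$ holds on all of $\mathcal O$, and (6.1) holds with no error term. The uniformity in Theorem 5 therefore makes the implied constant independent of $\gamma_0$. ∎
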